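\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\pv}{\mathrm{p.v.}\,}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Level sets of Cauchy transforms]{Level sets of Cauchy transforms and applications to the Tolsa--Verdera problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tolsa and Verdera asked whether, degenerate cases aside, the Cauchy transform of a nonzero finite measure $\mu$ in the plane can vanish $\mu$-almost everywhere. We show that this happens only if $\mu$ is carried by a set of $\sigma$-finite length. More generally, the same is true of the restriction of any complex measure to any level set of its Cauchy transform. The proof uses a form of Garabedian's duality to reduce the problem to positive measures. As an application, we extend Wolff's theorem on harmonic measure to elliptic operators with Lipschitz coefficients in arbitrary bounded plane domains.
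\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite complex Borel measure on $\C$. The \textit{Cauchy transform} of $\mu$ is
$$
C\mu(z):=\int\frac{d\mu(w)}{z-w}.
$$
It is locally integrable and satisfies $\db C\mu=\pi\mu$ in the sense of distributions. Its \textit{principal value} at $x$ is
$$
\pv C\mu(x):=\lim_{\epsilon\to0}C_\epsilon\mu(x),\qquad
C_\epsilon\mu(x):=\int_{|w-x|\ge\epsilon}\frac{d\mu(w)}{x-w},
$$
whenever the limit exists.

If $C\mu$ vanishes almost everywhere with respect to area, then $\mu=0$. The situation is much less clear if we only know that $\pv C\mu$ vanishes $|\mu|$-almost everywhere. A point mass has this property, and so does the equilibrium measure of a segment. Tolsa and Verdera \cite{TV} asked whether $\mu$ must be zero once such degenerate cases are excluded. We make the exclusion precise as follows: \emph{If $\mu$ gives no mass to sets of finite length, and if $\pv C\mu=0$ holds $|\mu|$-almost everywhere, is $\mu=0$?}

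The answer is known to be yes in three settings. First, Tolsa and Verdera proved that $\mu=0$ under additional quantitative hypotheses on $\mu$. Melnikov, Poltoratski and Volberg \cite{MPV} later reached the same conclusion for every measure without atoms such that $\sup_\epsilon|C_\epsilon\mu|\in L^1(|\mu|)$, and showed that weak $L^1$ is not enough. Second, the part of $\mu$ that is absolutely continuous with respect to area vanishes on every level set of $C\mu$. This follows from differentiability theorems for singular integrals, see \cite{ABC,APR}. Third, when $\mu$ is a harmonic measure, the question is contained in Wolff's theorem \cite{W93} that harmonic measure in the plane is carried by a set of $\sigma$-finite length. That theorem sharpened the work of Makarov \cite{MAK} and of Jones and Wolff \cite{JW}. To our knowledge the general case has remained open, even for positive measures.

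This article has two aims:
\begin{itemize}
\item to answer the question for all complex measures, with no integrability assumption;
\item to do so locally, when the transform is constant on only part of $\mu$.
\end{itemize}
To state the result, set
$$
S_\mu:=\Bigl\{x:\ \limsup_{r\to0}\frac{|\mu|(B(x,r))}{r}>0\Bigr\}.
$$
This set always has $\sigma$-finite length \cite[Theorem 6.9]{MAT}.

\begin{theorem}\label{main1}
Let $\mu$ be a finite complex Borel measure on $\C$, and let $c\in\C$. Then
$$
|\mu|\bigl(\{x:\pv C\mu(x)=c\}\setminus S_\mu\bigr)=0.
$$
In particular, if $\pv C\mu=0$ holds $|\mu|$-almost everywhere, then $\mu$ is carried by a set of $\sigma$-finite length. If, in addition, $\mu$ gives no mass to sets of finite length, then $\mu=0$.
\end{theorem}

We deduce this from a statement with no exceptional set. Write $[g]_{x,r}$ for the area mean of $g$ over the disk $B(x,r)$. We call $x$ a \textit{Lebesgue zero} of $\psi$ if $[|\psi|]_{x,r}\to0$ as $r\to0$, and we denote the Borel set of these points by $Z(\psi)$.

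\begin{theorem}\label{main2}
Let $\Omega\subseteq\C$ be open, and let $\psi\in L^1_{\rm loc}(\Omega)$ be such that $\mu:=\db\psi$ is a locally finite complex measure. Then $|\mu|(Z(\psi))=0$.
\end{theorem}

For functions of bounded variation this is classical \cite[Proposition 3.92]{AFP}. However, the functions in Theorem \ref{main2} need not have bounded variation.

We adapt Garabedian's duality \cite{GARA}, which also underlies the method of Younsi and Ransford \cite{YR}. Let $K$ be a compact set whose complement in the sphere is a domain with analytic boundary. They enclose the analytic capacity $\gamma(K)$ between two extremal problems,
\begin{equation}\label{yr}
2\Re h'(\infty)-\frac1{2\pi}\int_{\partial K}|h|^2|dz|\ \le\ \gamma(K)\ \le\ \frac1{2\pi}\int_{\partial K}|g|^2|dz|,
\end{equation}
where $g,h$ are holomorphic off $K$ and continuous up to the boundary, with $g(\infty)=1$ and $h(\infty)=0$. Equality holds for $g=q$ and $h=fq$, where $f$ is the Ahlfors function and $q^2/2\pi i$ is the Garabedian function. The two bounds meet because
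\begin{equation}\label{szego}
\frac1{2\pi i}\,fq^2\,dz=\frac1{2\pi}\,|q|^2|dz|\qquad\text{on }\partial K.
\end{equation}
Thus duality produces a multiplier $f$, of modulus at most one, that turns a complex measure into a positive one. We shall attach a pair of dual problems to an arbitrary function $\psi$. The side involving positive measures can be evaluated by potential theory. The absence of a gap then supplies test functions on the other side, and these prove the theorem.

Section \ref{sec2} collects three elementary lemmas. In Section \ref{sec3} we estimate the Riesz measure of a Lipschitz subharmonic function on the set where its gradient is small. Section \ref{sec4} removes the Lipschitz hypothesis, which settles the case of positive measures. In Section \ref{sec5} we set up the duality and prove Theorems \ref{main1} and \ref{main2}. Section \ref{sec6} contains examples, and Section \ref{sec7} gives applications to elliptic measure and to the measures \eqref{szego}.

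Throughout, $\Omega$ is an open subset of $\C$, $dA$ is area measure, and length means one-dimensional Hausdorff measure. Subharmonic functions are assumed to be locally integrable, and $\Delta u=4\db\partial u$ denotes the Riesz measure of $u$. In estimates, $C$ is a constant that may change from line to line.

\section{Preliminaries on Cauchy transforms and subharmonic functions}\label{sec2}

\subsection{Principal values and Lebesgue zeros}
The following standard estimate connects the two main theorems.

\begin{lemma}\label{pvlemma}
Let $\mu$ be a finite complex measure, and let $x\notin S_\mu$. Then
$$
\bigl[\,|C\mu-C_{2r}\mu(x)|\,\bigr]_{x,r}\to0\qquad(r\to0).
$$
\end{lemma}

\begin{proof}
Put $m(t):=|\mu|(B(x,t))$, so that $m(t)/t$ is bounded and tends to $0$ with $t$. Since $\int_{B(x,r)}|z-w|^{-1}dA(z)\le2\pi r$ for every $w$, the part of $\mu$ in $B(x,2r)$ contributes at most $2m(2r)/r$ to the mean. If $|z-x|<r$ and $|w-x|\ge2r$, then
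$$
\Bigl|\frac1{z-w}-\frac1{x-w}\Bigr|\le\frac{2r}{|x-w|^2}.
$$
Hence the rest of $\mu$ contributes at most
$$
4r\int_{2r}^\infty\frac{m(t)}{t^3}\,dt=4\int_2^\infty\frac{m(rs)}{rs}\,\frac{ds}{s^2},
$$
which tends to $0$ by dominated convergence.
\end{proof}

\subsection{Critical points and contact sets}
Let $u$ be subharmonic in $\Omega$. We say that $x\in\Omega$ is a \textit{critical point} of $u$ if $u(x)>-\infty$ and
$$
u(z)\le u(x)+o(|z-x|)\qquad(z\to x).
$$
For $\eta>0$ and an integer $j\ge1$, let $F(u;\eta,j)$ be the set of $x\in\Omega$ such that
$$
u(x)\ge-j\quad\text{and}\quad u(z)\le u(x)+\eta|z-x|\qquad(z\in\Omega\cap B(x,1/j)).
$$
These sets increase with $j$, and they are closed in $\Omega$ because $u$ is upper semicontinuous. The set of critical points is $\bigcap_{\eta}\bigcup_jF(u;\eta,j)$, so it is a Borel set.

\begin{lemma}\label{primitive}
Let $X$ be integrable on a disk $B$, and suppose that $\nu:=\db X$ is a finite positive measure on $B$. Then there is a subharmonic function $u$ on $B$ with $\Delta u=\nu$ such that every point of $Z(X)$ is a critical point of $u$.
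\end{lemma}

\begin{proof}
Let $u_0(z):=\frac1{2\pi}\int\log|z-w|\,d\nu(w)$. Then $X-4\partial u_0$ is holomorphic in $B$, so it equals $G'$ for some holomorphic $G$. The function $u:=u_0+\frac12\Re G$ is subharmonic and lies in $W^{1,1}_{\rm loc}(B)$. It satisfies $\Delta u=\nu$ and $|\nabla u|=|X|/2$.

Let $x\in Z(X)$ and put $u_r:=[u]_{x,r}$. By Poincar\'e's inequality, $[|u-u_r|]_{x,r}=o(r)$, and hence $|u_r-u_{r/2}|=o(r)$. Since $u_r\to u(x)$, summing over dyadic radii shows that $u(x)$ is finite and that $|u_r-u(x)|=o(r)$. If $|z-x|=r/2$, the submean inequality on $B(z,r/2)$ now gives
$$
u(z)-u(x)\le4\,[|u-u(x)|]_{x,r}=o(r).\qedhere
$$
\end{proof}

The next lemma goes back to de la Vall\'ee Poussin and Grishin, see \cite{SOD}. We include the short proof.

\begin{lemma}\label{contact}
Let $u\le v$ be subharmonic in $\Omega$, and let $E$ be a Borel set on which $u=v>-\infty$. Then $\Delta u(E)\le\Delta v(E)$.
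\end{lemma}

\begin{proof}
For $x\in E$ and small $r$, Jensen's formula gives
\begin{equation}\label{jensen}
\int_0^r\Delta u(\overline B(x,t))\,\frac{dt}t\le\int_0^r\Delta v(\overline B(x,t))\,\frac{dt}t<\infty.
\end{equation}
By the differentiation theorem for Radon measures \cite[Theorem 2.12]{MAT}, the ratio $\Delta v(\overline B(x,t))/\Delta u(\overline B(x,t))$ has a limit $D(x)$ as $t\to0$ for $\Delta u$-almost every $x$, and $\int_ED\,d(\Delta u)\le\Delta v(E)$. By \eqref{jensen}, we have $D\ge1$ at $\Delta u$-almost every point of $E$.
\end{proof}

\section{Estimates for the Riesz measure in the case of bounded gradient}\label{sec3}

Carleson \cite{CAR} and Jones and Wolff \cite{JW} studied harmonic measure through a lower bound for the integral of $\log|\nabla g|$, where $g$ is a Green function. We need such a bound for general subharmonic functions. It comes from the total curvature of the level curves.

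\begin{theorem}\label{entropy}
Let $w\in C^\infty(\C)$ be subharmonic, with $|\nabla w|\le M$. Suppose that $w(z)=a\log|z|+b$ for $|z|\ge R$, where $a>0$. Then, for $0<\eta<M$,
$$
\int_{\{|\nabla w|\le\eta\}}\Delta w\,dA\le2\pi a\,\frac{\log(eMR/a)}{\log(M/\eta)}.
$$
\end{theorem}

\begin{proof}
Let $B:=B(0,R)$. Then $\Delta w$ vanishes off $B$ and $\int_B\Delta w\,dA=2\pi a$. Write $p:=|\nabla w|$ and $p_\delta:=(p^2+\delta^2)^{1/2}$, where $\delta>0$. We have
$$
\dv(\log p_\delta\,\nabla w)=\log p_\delta\,\Delta w+\frac{D^2w(\nabla w,\nabla w)}{p_\delta^2}.
$$
With $M_\delta:=(M^2+\delta^2)^{1/2}$, the divergence theorem gives
\begin{equation}\label{div}
\int_B\log\frac{M_\delta}{p_\delta}\,\Delta w\,dA
=2\pi a\log\frac{M_\delta}{((a/R)^2+\delta^2)^{1/2}}+\int_B\frac{D^2w(\nabla w,\nabla w)}{p_\delta^2}\,dA.
\end{equation}
On the set $\{p>0\}$, put $\kappa:=\dv(\nabla w/p)$. Then
$$
\frac{D^2w(\nabla w,\nabla w)}{p^2}=\Delta w-p\kappa,
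$$
and in particular $p\kappa$ is bounded on $B\cap\{p>0\}$. As $\delta\to0$, the last integral in \eqref{div} tends to
\begin{equation}\label{limit}
\int_{B\cap\{p>0\}}(\Delta w-p\kappa)\,dA\le2\pi a-\int_{B\cap\{p>0\}}p\kappa\,dA.
\end{equation}

We claim that the integral on the right of \eqref{limit} is nonnegative. By the maximum principle, $w<s_0:=a\log R+b$ in $B$. By Sard's theorem, for almost every $s<s_0$ the set $\{w=s\}$ is a finite union of smooth Jordan curves in $B$, on which $p>0$. Let $\Gamma$ be one of them. The maximum principle gives $w\le s$ inside $\Gamma$, so $\nabla w/p$ is the outward normal of $\Gamma$. Therefore $\kappa$ is the curvature of $\Gamma$, and $\int_\Gamma\kappa\,|dz|=2\pi$. The coarea formula now gives
$$
\int_{B\cap\{p>0\}}p\kappa\,dA=\int_{-\infty}^{s_0}\Bigl(\int_{\{w=s\}}\kappa\,|dz|\Bigr)ds\ge0,
$$
as claimed.

The integrand on the left of \eqref{div} is nonnegative. Keeping only the set $\{p\le\eta\}$ and letting $\delta\to0$, we obtain
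$$
\log\frac M\eta\int_{\{p\le\eta\}}\Delta w\,dA\le2\pi a\log\frac{MR}a+2\pi a.\qedhere
$$
\end{proof}

\begin{corollary}\label{lipschitz}
Let $v$ be subharmonic and $M$-Lipschitz on $\C$. Suppose that $v(z)=a\log|z|+b$ for $|z|\ge1$, where $a>0$. Then $\Delta v$ gives no mass to the set of critical points of $v$.
\end{corollary}

\begin{proof}
Fix a smooth radial function $\phi\ge0$ with integral $1$ and compact support in $B(0,1)$, and put $\phi_\epsilon(z):=\epsilon^{-2}\phi(z/\epsilon)$. Let $F:=F(v;\eta,j)$ and $0<\epsilon<1/(2j)$. The function $w:=v*\phi_\epsilon$ satisfies the hypotheses of Theorem \ref{entropy} with $R=2$.

Let $x\in F$. The mean of $v-v(x)$ over $B(x,2\epsilon)$ is nonnegative, so
$$
\int_{B(x,2\epsilon)}|v-v(x)|\,dA\le2\int_{B(x,2\epsilon)}(v-v(x))^+\,dA\le16\pi\eta\epsilon^3.
$$
Since $\nabla w=(v-v(x))*\nabla\phi_\epsilon$, it follows that $|\nabla w|\le C_0\eta$ on $B(x,\epsilon)$, where $C_0:=16\pi\|\nabla\phi\|_\infty$. Moreover, the integral of $\Delta w=\phi_\epsilon*\Delta v$ over the $\epsilon$-neighborhood of $F$ is at least $\Delta v(F)$. If $C_0\eta<M$, Theorem \ref{entropy} therefore gives
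$$
\Delta v\bigl(F(v;\eta,j)\bigr)\le2\pi a\,\frac{\log(2eM/a)}{\log(M/(C_0\eta))}.
$$
Let $j\to\infty$, and then let $\eta\to0$.
\end{proof}

\section{Critical points in the case of an arbitrary subharmonic function}\label{sec4}

In \cite{JW,W93}, large values of the gradient are removed by a delicate modification of the domain. Since Theorem \ref{entropy} is not restricted to Green functions, we can modify the function instead, by passing to its least Lipschitz majorant.

\begin{theorem}\label{critical}
Let $u$ be subharmonic in $\Omega$. Then $\Delta u$ gives no mass to the set of critical points of $u$.
\end{theorem}

\begin{proof}
After a countable covering, a translation and a dilation, we may suppose that $\overline B(0,1)\subset\Omega$ and consider only critical points in $\overline B(0,1/4)$. Fix $j\ge12$, and let $E$ be the set of critical points in $F(u;1,j)\cap\overline B(0,1/4)$. It is enough to show that $\Delta u(E)=0$.

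We first make $u$ logarithmic near infinity. Choose $a>0$ such that $a\log(3/2)$ exceeds both $j$ and the maximum of $u$ on $\overline B(0,1)$. Put
$$
\ell(z):=a\log(2|z|),\qquad \ell^*(z):=a\log(2\max\{1,|z|\}).
$$
Then $\ell>u$ for $3/4\le|z|\le1$, and $\ell<-j$ for $|z|\le1/3$. Define $U:=\max\{u,\ell\}$ on $B(0,1)$ and $U:=\ell$ elsewhere. This function is subharmonic on $\C$, and it is majorized by the $a$-Lipschitz function $\ell^*$.

Let $x\in E$. Since $u(x)\ge-j$ and $B(x,1/j)\subset B(0,1/3)$, we have $U(x)=u(x)$ and
$$
U(\zeta)\le\max\{u(\zeta),u(x)\}\le u(x)+|\zeta-x|\qquad(|\zeta-x|<1/j).
$$
The first inequality shows that $x$ is a critical point of $U$. For $|\zeta-x|\ge1/j$, we have $U(\zeta)-u(x)\le a\log2+a|\zeta-x|+j$. Hence, with $M:=2(a+j(a+j))$,
\begin{equation}\label{cone}
U(\zeta)\le u(x)+\tfrac M2|\zeta-x|\qquad(x\in E,\ \zeta\in\C).
\end{equation}

Now define
$$
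v(z):=\sup_{\zeta\in\C}\bigl(U(\zeta)-M|\zeta-z|\bigr)=\sup_{t\in\C}\bigl(U(z+t)-M|t|\bigr).
$$
Since $M\ge a$, we have $U\le v\le\ell^*$, and so $v=\ell$ for $|z|\ge1$. The first formula shows that $v$ is $M$-Lipschitz. The second shows that $v$ is a supremum of subharmonic functions. Being continuous, $v$ is therefore subharmonic.

Let $x\in E$ and $z\in\C$. If $|\zeta-x|\ge2|z-x|$, then $|\zeta-z|\ge|\zeta-x|/2$, and \eqref{cone} gives $U(\zeta)-M|\zeta-z|\le U(x)$. Consequently,
$$
v(z)\le\sup\{U(\zeta):|\zeta-x|\le2|z-x|\}.
$$
It follows that $v(x)=u(x)$ and that $x$ is a critical point of $v$. By Corollary \ref{lipschitz}, $\Delta v(E)=0$. Since $u\le v$ in $B(0,1)$, Lemma \ref{contact} gives $\Delta u(E)=0$.
\end{proof}

Applying Lemma \ref{primitive} and Theorem \ref{critical} on small disks, we obtain Theorem \ref{main2} for positive measures:

\begin{corollary}\label{positive}
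Let $X\in L^1_{\rm loc}(\Omega)$, and suppose that $\nu:=\db X$ is a positive measure. Then $\nu(Z(X))=0$.
\end{corollary}

\section{Duality and the case of complex measures}\label{sec5}

When $\db\psi$ is complex, there is no real potential $u$, and hence no maximum principle. It does not help to discard a small non-positive part of the measure, since this changes the zero set of $\psi$. On the other hand, multiplying $\psi$ by a bounded function preserves its Lebesgue zeros. Formula \eqref{szego} suggests where to look for the multiplier.

\subsection{A pair of extremal problems}
Let $\Omega$ be bounded, let $\psi\in L^1(\Omega)$, and let $E$ and $L$ be disjoint compact subsets of $\Omega$. For $H\in C_c^\infty(\Omega)$, put
$$
N(H):=\int_\Omega|\psi|\,|\db H|\,dA+\int_L|H|\,dA.
$$
Let $\mathcal C$ be the set of $H\in C^\infty_c(\Omega)$ such that $\Re H\ge0$ on $\Omega$ and $\Re H\ge1$ on $E$. Let $\mathcal P$ be the set of positive Radon measures on $\Omega$ of the form
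$$
\nu=\db(f\psi)+k\,\mathbf 1_L\,dA,
$$
where $f$ and $k$ are measurable functions of modulus at most $1$.

\begin{theorem}\label{duality}
With this notation,
$$
\inf\{N(H):H\in\mathcal C\}=\max\{\nu(E):\nu\in\mathcal P\}.
$$
\end{theorem}

As in \eqref{yr}, each test function on one side bounds the other side, and there is no gap. The extremal $f$ plays the part of the Ahlfors function.

\begin{proof}
If $H\in\mathcal C$ and $\nu\in\mathcal P$, then
$$
\nu(E)\le\Re\int H\,d\nu=\Re\Bigl(-\int_\Omega f\psi\,\db H\,dA+\int_LkH\,dA\Bigr)\le N(H).
$$
Let $m$ be the infimum. It remains to find $\nu\in\mathcal P$ with $\nu(E)\ge m$. If $m=0$, take $\nu=0$.

Suppose that $m>0$, and give $L^1(\Omega)\oplus L^1(L)$ the sum norm. The convex set $\{(-\psi\,\db H,\,H|_L):H\in\mathcal C\}$ does not meet the open ball of radius $m$ about the origin. By the Hahn--Banach theorem, there are $f$ and $k$ of modulus at most $1$ such that the distribution $\Lambda:=\db(f\psi)+k\mathbf 1_L$ satisfies
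\begin{equation}\label{hb}
\Re\Lambda(H)\ge m\qquad(H\in\mathcal C).
\end{equation}
Fix $H_0\in\mathcal C$. If $G\in C_c^\infty(\Omega)$ and $\Re G\ge0$, then $H_0+tG\in\mathcal C$ for all $t>0$, so $\Re\Lambda(G)\ge0$. Taking $G=\pm i\varphi$ with $\varphi$ real shows that $\Lambda$ is real. Taking $G\ge0$ then shows that $\Lambda$ is a positive measure $\nu$. Thus $\nu\in\mathcal P$. Finally, \eqref{hb} gives $\int H\,d\nu\ge m$ for every real $H\in\mathcal C$, and so $\nu(E)\ge m$ by outer regularity.
\end{proof}

\begin{corollary}\label{zero}
If $E\subseteq Z(\psi)$, then $\inf\{N(H):H\in\mathcal C\}=0$.
\end{corollary}

\begin{proof}
Let $\nu\in\mathcal P$. On the open set $\Omega\setminus L$, which contains $E$, we have $\nu=\db(f\psi)$. Also $E\subseteq Z(f\psi)$, because $|f|\le1$. By Corollary \ref{positive}, $\nu(E)=0$. Now apply Theorem \ref{duality}.
\end{proof}

\subsection{Proof of the main theorems}
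We exponentiate the test functions of Corollary \ref{zero}, as in Forelli's lemma from the proof of the abstract F.~and M.~Riesz theorem \cite[Chapter II]{GAM}.

\begin{proof}[Proof of Theorem \ref{main2}]
It suffices to show that $|\mu|(E)=0$ for every compact $E\subseteq Z(\psi)$. Shrinking $\Omega$ around $E$, we may suppose that $\Omega$ is bounded, that $\psi\in L^1(\Omega)$ and that $|\mu|(\Omega)<\infty$. Let $(L_n)$ be an increasing sequence of compact sets with union $\Omega\setminus E$. By Corollary \ref{zero}, there are $H_n\in\mathcal C$ with
$$
\int_\Omega|\psi|\,|\db H_n|\,dA+\int_{L_n}|H_n|\,dA\le\frac1{n^2}.
$$
Put $G_n:=e^{-nH_n}$. Then $|G_n|\le1$ on $\Omega$ and $|G_n|\le e^{-n}$ on $E$. Moreover, $|\db G_n|\le n|\db H_n|$ and $|1-G_n|\le n|H_n|$, so that
$$
\int_\Omega|\psi|\,|\db G_n|\,dA+\int_{L_n}|1-G_n|\,dA\le\frac1n.
$$
In particular, $G_n\to1$ in measure on $\Omega\setminus E$. By Lebesgue's differentiation theorem, $\psi=0$ at area-almost every point of $E$. Hence $G_n\psi\to\psi$ in $L^1(\Omega)$.

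Let $\varphi\in C_c^\infty(\Omega)$ with $|\varphi|\le1$. Then
$$
\int\varphi G_n\,d\mu=-\int\psi G_n\,\db\varphi\,dA-\int\psi\varphi\,\db G_n\,dA\ \longrightarrow\ -\int\psi\,\db\varphi\,dA=\int\varphi\,d\mu.
$$
The left side has modulus at most $|\mu|(\Omega\setminus E)+e^{-n}|\mu|(E)$. Therefore $|\int\varphi\,d\mu|\le|\mu|(\Omega\setminus E)$. Taking the supremum over $\varphi$, we get $|\mu|(\Omega)\le|\mu|(\Omega\setminus E)$, that is, $|\mu|(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\psi:=C\mu-c$, so that $\db\psi=\pi\mu$. By Lemma \ref{pvlemma}, every $x\notin S_\mu$ with $\pv C\mu(x)=c$ belongs to $Z(\psi)$. The result follows from Theorem \ref{main2}.
\end{proof}

\begin{corollary}
Let $\mu$ be a finite complex measure, and let $c\in\C$. The set of points at which the integral $C\mu$ converges absolutely and equals $c$ has $|\mu|$-measure zero.
\end{corollary}

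\begin{proof}
At such a point $x$, we have $|\mu|(B(x,r))/r\le\int_{B(x,r)}|x-w|^{-1}d|\mu|(w)\to0$, so $x\notin S_\mu$.
\end{proof}

\section{Examples}\label{sec6}

\begin{example}
{\em The segment.}

Let $d\mu=dx/(\pi\sqrt{1-x^2})$ on $(-1,1)$. Then $C\mu(z)=1/\sqrt{z^2-1}$ off the segment, and $\pv C\mu=0$ on $(-1,1)$. This measure gives no mass to sets of zero length, so $\sigma$-finite length cannot be replaced by zero length in Theorem \ref{main1}. The two boundary values of $C\mu$ are opposite and nonzero, so no point of $(-1,1)$ is a Lebesgue zero.
\end{example}

\begin{example}
{\em Sets of dimension greater than one.}

Let $K$ be a compact set with $0<\mathcal H^s(K)<\infty$, where $s>1$. Let $b_1,b_2$ be integrable with respect to $\mathcal H^s|_K$, and suppose that the Cauchy transforms of $b_1\mathcal H^s|_K$ and $b_2\mathcal H^s|_K$ have the same principal values on a Borel set $E\subseteq K$. Sets of $\sigma$-finite length are $\mathcal H^s$-null. Applying Theorem \ref{main1} to the difference of the two measures, we see that $b_1=b_2$ almost everywhere on $E$. No assumption is made on the densities off $E$.
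\end{example}

\begin{remark}
Theorem \ref{main1} does not classify the measures on sets of $\sigma$-finite length whose Cauchy transforms vanish almost everywhere. For these, the criterion of \cite{MPV} gives information that our theorem does not.
\end{remark}

\section{Applications to elliptic measure and to the Szeg\H o measure}\label{sec7}

\subsection{Elliptic measure}
We begin with a general statement about nonnegative functions.

\begin{theorem}\label{nonneg}
Let $u\in L^1_{\rm loc}(\Omega)$ be nonnegative, and suppose that $\mu:=\Delta u$ is a locally finite signed measure. Then $|\mu|(Z(u)\setminus S_\mu)=0$.
\end{theorem}

\begin{proof}
Let $x\in Z(u)\setminus S_\mu$. By Jensen's formula, the mean of $u$ over the circle $|z-x|=t$ agrees for almost every $t$ with a locally absolutely continuous function whose derivative is $\mu(B(x,t))/(2\pi t)=o(1)$. This function has a limit as $t\to0$, and the limit is $0$ because $x\in Z(u)$. Hence $[u]_{x,r}=o(r)$.

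On $B:=B(x,r)$, write $u=P+h$, where
$$
P(z):=\frac1{2\pi}\int_B\log\frac{|z-w|}r\,d\mu(w)
$$
and $h$ is harmonic. We have $[|P|]_{x,r}+r[|\nabla P|]_{x,r}\le C|\mu|(B)$, and $|\nabla h|\le Cr^{-1}[|h|]_{x,r}$ on $B(x,r/2)$. Since $u\ge0$, it follows that
$$
[|\nabla u|]_{x,r/2}\le\frac Cr\bigl([u]_{x,r}+|\mu|(B)\bigr)\to0.
$$
Thus $x$ is a Lebesgue zero of $\psi:=4\partial u$. As $\db\psi=\mu$, Theorem \ref{main2} applies.
\end{proof}

Now let $\mathbf A$ be a bounded real $2\times2$ matrix function on $\C$, Lipschitz and uniformly elliptic, but not necessarily symmetric. Guill\'en-Mola, Prats and Tolsa \cite{GPT} extended Wolff's theorem to the operator $\dv\mathbf A\nabla$ in Reifenberg flat domains with small constant. Guill\'en-Mola has treated further cases by quasiconformal changes of variable. It turns out that no geometric condition is needed.

\begin{corollary}\label{elliptic}
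Let $\Omega$ be any bounded domain in $\C$. The elliptic measure $\omega$ of $\dv\mathbf A\nabla$ in $\Omega$ is carried by a set of $\sigma$-finite length.
\end{corollary}

\begin{proof}
Let $z_0$ be the pole of $\omega$, and let $g\ge0$ be the Green function of the adjoint operator with pole $z_0$, extended by zero. We use the standard facts that, away from $z_0$, the function $g$ is in $W^{1,2}$ and satisfies $\dv(\mathbf A^T\nabla g)=\omega$, and that near $\partial\Omega$ it agrees with a function in $W_0^{1,2}(\Omega)$. By the last property, every point of $\partial\Omega$ outside a set of capacity zero lies in $Z(g)$, see \cite[Chapter 4]{HKM}. The measure $\omega$ is locally in $W^{-1,2}$, so it vanishes on sets of capacity zero. Hence $\omega$ is carried by $Z(g)$.

Near a point of $\partial\Omega$, write $\mathbf A^T=\mathbf A_s+\beta_0J$, where $\mathbf A_s$ is symmetric and $J$ is rotation by $\pi/2$. By the Korn--Lichtenstein theorem on isothermal coordinates, there is a local orientation-preserving $C^1$ diffeomorphism $\Phi$ such that $D\Phi\,\mathbf A_sD\Phi^T$ is scalar. The function $u:=g\circ\Phi^{-1}$ then satisfies
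$$
\dv\bigl((\alpha I+\beta J)\nabla u\bigr)=\Phi_*\omega,
$$
where $\alpha:=\sqrt{\det\mathbf A_s}\circ\Phi^{-1}$ and $\beta:=\beta_0\circ\Phi^{-1}$ are locally Lipschitz. Test this equation against $\varphi/\alpha$, with $\varphi$ smooth, and use $\dv(J\nabla u)=0$. We obtain
$$
\Delta u=\alpha^{-1}\Phi_*\omega+b\,dA,\qquad|b|\le C|\nabla u|.
$$
Since $\nabla u=0$ almost everywhere on $\{u=0\}$, the last term vanishes on $Z(u)$. By Theorem \ref{nonneg}, the restriction of $\Phi_*\omega$ to $Z(u)$ is carried by a set of $\sigma$-finite length. Lebesgue zeros and $\sigma$-finite length are both preserved by $\Phi^{\pm1}$, and the result follows.
\end{proof}

\begin{remark}
For $\mathbf A=I$, this is Wolff's theorem \cite{W93}. The argument is special to the plane, through the total curvature of level curves in Theorem \ref{entropy}. Indeed, Wolff \cite{W95} constructed domains in $\mathbb R^3$ whose harmonic measure has dimension greater than $2$.
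\end{remark}

\subsection{The Szeg\H o measure}
We finish by returning to \eqref{yr}. Let $K$ be a compact set with connected complement. Let $(K_n)$ decrease to $K$, where $K\subset\operatorname{int}K_n$ and the complement of $K_n$ in the sphere is a domain with analytic boundary. Denote by $\sigma_n$ the measure \eqref{szego} for $K_n$, and let $\sigma$ be a weak-$*$ limit point of $(\sigma_n)$. It is a positive measure on $K$ of total mass $\gamma(K)$.

\begin{corollary}
Suppose that
$$
\liminf_{r\to0}\frac{\gamma(K\cap\overline B(x,r))}r>0\qquad(x\in K).
$$
Then $\sigma$ is carried by a set of $\sigma$-finite length.
\end{corollary}

\begin{proof}
By Corollary \ref{positive}, it suffices to show that each $x\in K\setminus S_\sigma$ is a Lebesgue zero of $C\sigma$. Let $L:=K\cap\overline B(x,r)$. Choose $h$ holomorphic off $L$ with $|h|\le1$, $h(\infty)=0$ and $h'(\infty)=\gamma(L)$. Choose $\varphi\in C_c^\infty(B(x,3r))$ with $0\le\varphi\le1$, $\varphi=1$ on $B(x,2r)$ and $|\db\varphi|\le C/r$. Then $\int h\,\db\varphi\,dA=-\pi\gamma(L)$.

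By \eqref{szego} and Cauchy's theorem, $C\sigma_n$ vanishes in the interior of $K_n$, which contains $L$. Hence $\db(h\,C\sigma_n)=\pi h\sigma_n$, and so
$$
\Bigl|\int C\sigma_n\,h\,\db\varphi\,dA\Bigr|\le\pi\int\varphi\,d\sigma_n.
$$
The Cauchy transform of $h\,\db\varphi\,dA$ is continuous, so the same inequality holds for $\sigma$. With $c_r:=C_{6r}\sigma(x)$, Lemma \ref{pvlemma} now gives
$$
\pi|c_r|\,\gamma(L)\le\pi\sigma(B(x,3r))+\frac Cr\int_{B(x,3r)}|C\sigma-c_r|\,dA=o(r).
$$
By hypothesis, it follows that $c_r\to0$. A second application of Lemma \ref{pvlemma} shows that $x\in Z(C\sigma)$.
\end{proof}

\end{document}
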